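# Inference in Linear Regression Models with Many Covariates and Dependent Errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regressions with many controls are routinely reported with clustered, spatial or autocorrelation robust standard errors, which are in general inconsistent when the number of controls is proportional to the sample size. Cattaneo, Jansson and Newey (2018) treated uncorrelated errors and conjectured that their results extend to dependent ones. We propose a single variance estimator that yields asymptotically exact $t$-tests under serial, spatial, cluster and multiway dependence. It needs no leverage or invertibility condition, provided the mean of the regressor of interest is approximately linear in the controls. Without this proviso the conjecture is false. Under weak dependence, the classical conditions on bandwidths and cluster sizes suffice. Under unrestricted dependence within $G$ clusters of size $L$, the minimax rate of variance estimation is $\min\{LG^{-1/2},G^{-1/3}\}$ rather than the classical $G^{-1/2}$. Our estimator attains this rate, whereas all unbiased quadratic forms in the residuals can be inconsistent.

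*Keywords:* many regressors, clustering, HAC estimation, standard errors, minimax rates.

## 1 Introduction

To estimate the effect of one variable, researchers often control for a great many others, such as fixed effects, interactions and series terms. Their data are usually grouped, ordered in time or spread over space, so they also report standard errors that allow for dependence. The formulas in common use (Liang and Zeger, 1986; Newey and West, 1987; Conley, 1999; Cameron, Gelbach and Miller, 2011) were designed for a fixed number of covariates.

We study inference on the scalar $\beta$ in
$$y=x\beta+W\gamma+u, \tag{1}$$
where $y,x,u\in\mathbb R^n$, the matrix $W$ has rank $K$, and $K/n$ need not vanish. Cattaneo, Jansson and Newey (2018), henceforth CJN, showed that Eicker–White standard errors fail in this setting. They gave a consistent replacement for uncorrelated errors when all leverages stay below $1/2$, and conjectured an extension to clustered, spatial and time series dependence.

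We obtain three main results. The first concerns weak dependence. If the mean of $x$ is approximately linear in $W$, our estimator is consistent for essentially arbitrary $W$, under the usual bandwidth conditions and for clusters of any size $o(n)$. The coefficients $\gamma$ are unrestricted.

The second concerns strong dependence, such as shocks common to a whole cluster. Here many covariates make the problem harder. With $G$ large clusters, no estimator can improve on the rate $G^{-1/3}$, even if every leverage is small. Exactly unbiased estimators may not converge at all. Our estimator accepts a small bias and attains the optimal rate for all cluster sizes above a constant, without knowing the strength of the dependence.

The third shows where the conjecture fails. If the mean of $x$ is not approximately linear, consistent variance estimation can be impossible under CJN's leverage condition, even with clusters of bounded size. It can also be impossible under two-way clustering when the error covariance depends on $x$.

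These results add to a literature that has concentrated on unbiased estimators. CJN's estimator goes back to Hartley, Rao and Kiefer (1969) and Rao (1970). D'Adamo (2019) extends it to bounded clusters, assuming that a certain matrix has a bounded inverse, and leaves serial and spatial dependence open. Verdier (2020) treats sparsely matched two-way panels. Kolesár, Min, Wang and Zhang (2026) report an extension to growing clusters by Cattaneo, Gong, Jansson and Newey (2022).

A second line of work leaves observations out (Kline, Saggio and Sølvsten, 2020; Jochmans, 2022) or leaves clusters out (Anatolyev and Ng, 2026; Kolesár et al., 2026). These estimators require the model to remain estimable after each deletion, and they are not invariant to $\gamma$. The jackknife of Hansen (2025) is never downward biased, but is conservative in general.

The closest work is Chen (2026a,b). The first paper writes cluster-robust variance estimation as a linear inverse problem, solves it iteratively, and gives conditions for consistency. The second characterizes identification from residuals for general dependence patterns. We use the same operator formulation, and our unregularized weights are the minimum-norm weights of Rao (1970) and Kolesár et al. (2026, Lemma 2.1). To our knowledge, the consistency theorems under serial, spatial and multiway dependence, the minimax rate, and the impossibility results are new.

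Section 2 describes the estimator, Section 3 states the assumptions, and Section 4 gives the results. Section 5 concludes. All proofs are in the appendix.

## 2 Overview of Results

We condition on $W$ and treat it as nonrandom. Let $P$ be the projection on its columns, and put
$$M=I-P,\qquad \hat v=Mx,\qquad \hat\beta=\hat v'y/\|\hat v\|^2,\qquad \hat u=M(y-x\hat\beta).$$
Let $U=u-\mathbb E[u|x]$ and $\Omega=\mathbb E[UU'|x]$. We want an estimator $\hat\Sigma$ of $\Sigma=\hat v'\Omega\hat v$ such that
$$\|\hat v\|^2(\hat\beta-\beta)/\hat\Sigma^{1/2}\to_d\mathcal N(0,1). \tag{2}$$

The researcher specifies a symmetric, reflexive relation $i\sim j$, for example "same cluster" or "at most $h$ periods apart". Let $L\le n$ be a known bound on $\max_i\#\{j:j\sim i\}$, and put $G=n/L$. With equal clusters, $G$ is the number of clusters.

Give $n\times n$ matrices the inner product $\langle A,B\rangle=\operatorname{tr}A'B$, with norm $\|\cdot\|_F$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm. Let $\mathcal B$ set to zero all entries with $i\not\sim j$, and let $\mathcal M(A)=MAM$. Both maps are orthogonal projections, so $\Phi=\mathcal{MBM}$ has eigenvalues in $[0,1]$.

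The conventional estimator is $\sum_{i\sim j}\hat v_i\hat v_j\hat u_i\hat u_j=\hat u'\Phi(\hat v\hat v')\hat u$. We use instead
$$\hat\Sigma(\epsilon)=\hat u'A_\epsilon\hat u,\qquad A_\epsilon=T_\epsilon(\hat v\hat v'),\qquad T_\epsilon=\Phi(\Phi+\epsilon)^{-1}.$$
The limit $T_0$ is the projection on the range of $\mathcal{MB}$. Equivalently, $\hat\Sigma(\epsilon)=\sum_{i\sim j}\Lambda_{ij}\hat u_i\hat u_j$, where $\Lambda=\mathcal B\Lambda$ solves the ridge equation
$$\mathcal B(M\Lambda M)+\epsilon\Lambda=\mathcal B(\hat v\hat v').$$
This equation is solvable even at $\epsilon=0$.

We regularize only as much as is needed to keep the weights small. Define
$$\hat\eta=\Big(\frac1G+\frac{\|\mathcal B(\hat v\hat v')\|_F^2}{\|\hat v\|^4}\Big)^{1/3},\qquad \hat\epsilon=\min\{\epsilon\ge0:\|A_\epsilon\|_F\le\hat\eta\|\hat v\|^2\},\qquad \hat\Sigma=\hat\Sigma(\hat\epsilon).$$
Since $\phi^2/(\phi+\epsilon)^2\le\phi/(4\epsilon)$, we have $\|A_\epsilon\|_F^2\le\|\mathcal B(\hat v\hat v')\|_F^2/(4\epsilon)$. Hence $\hat\epsilon$ exists and
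$$\hat\epsilon\le\hat\eta/4<1. \tag{3}$$

The intuition is as follows. The noise in $\hat u'A\hat u$ is governed by $\|A\|_F$. The weights $A=\hat v\hat v'$ satisfy $\langle A,\Omega\rangle=\Sigma$, but their norm is of order $n$, which is too large. Applying $T_0$ preserves this identity when $\Omega=\mathcal B\Omega$. Moreover, $T_0$ projects on a space of dimension at most $nL$ that does not depend on $x$. If $x$ is weakly dependent, the norm therefore drops to order $\sqrt{nL}$, however badly conditioned $\Phi$ is.

If $x$ has cluster-level shocks, the projection may gain nothing. Regularization then gives a relative standard deviation of order $(G\epsilon)^{-1/2}$. The relative bias is only of order $\epsilon$, because the covariances of $x$ and $u$ are both block diagonal. Balancing the two gives $G^{-1/3}$.

## 3 Setup

### 3.1 Framework

All objects may depend on $n$, and $C$ denotes constants that do not. Put
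$$V=x-\mathbb Ex,\qquad S=\mathbb E[VV'],\qquad q=M\mathbb Ex,\qquad r=\mathbb E[u|x].$$

**Assumption 1 (Sampling).** One of the following holds.

**(S)** *Serial or spatial dependence.* The observations occupy distinct points of a countable metric space $(\mathcal Z,\mathsf d)$ whose balls of radius $\rho\ge1$ have at most $C\rho^p$ points. We set $i\sim j$ if $\mathsf d_{ij}\le h$, where $h\to\infty$, $h^p/n\to0$ and $L=O(h^p)$. Both $Z=V$ and, conditionally on $x$, $Z=U$ are functions of independent shocks indexed by $\mathcal Z$. For some fixed $s>0$,
$$\delta_{ij}:=\|Z_i-Z_i^{(j)}\|_{L^4}\le C(1+\mathsf d_{ij})^{-p-s},$$
where $Z^{(j)}$ is obtained by replacing shock $j$ with an independent copy.

**(C)** *Clusters.* The relation $\sim$ partitions the sample into clusters $g$, and the pairs of subvectors $(V_g,U_g)$ are independent across $g$.

**(N)** *Multiway or network dependence.* The relation $\sim$ is a dependency graph for $V$ and, conditionally on $x$, for $U$. That is, subvectors indexed by sets with no link between them are independent. Also, $\sum_i\hat v_i^4=O_p(n)$.

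**Assumption 2 (Design).** $G\to\infty$, $n/\|\hat v\|^2=O_p(1)$, $\mathbb P[\Sigma>0]\to1$, and $\mathbb EV_i^4+\mathbb E[U_i^4|x]\le C$ for all $i$.

**Assumption 3 (Approximations).** $\|q\|^2=O(L)$ and $\|Mr\|^2=o_p(\Sigma/\|\hat v\|^2)$.

We measure the strength of dependence by nonrandom numbers $\lambda,\mu\ge1$ such that, for all matrices $A$,
$$\|\Omega\|\le\lambda,\quad \mathbb V[U'AU|x]\le\lambda^2\|A\|_F^2,\qquad \|S\|\le\mu,\quad \mathbb V[V'AV]\le\mu^2\|A\|_F^2. \tag{4}$$
By Lemma 1 we can, and do, take $\lambda,\mu=O(1)$ under (S) and $\lambda,\mu=O(L)$ under (C) or (N). Under (C) they are bounded if the data within clusters satisfy the decay condition in (S) with common constants. The estimator does not use $\lambda$ or $\mu$.

Finally, under (C) define
$$\nu=\big(L+\max_g\mathbb E\|\hat v_g\|^2\big)/n.$$

### 3.2 Discussion of Assumptions

Condition (S) uses the functional dependence measure of Wu (2005). It allows nonlinear and nonstationary processes, and heteroskedasticity depending on $x$. Condition (C) places no restriction on dependence within clusters.

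Assumption 2 contains no leverage bound. Under (S) or (C), its condition on $\|\hat v\|$ holds whenever $\limsup K/n<1$ and the eigenvalues of $S$ are bounded away from zero. Indeed, $\|MV\|^2$ then has mean of order $n$ and variance $O(nL)$, by (4) or by (9) below.

The condition on $r$ is approximate strict exogeneity. Some such condition is needed, because with many merely predetermined regressors OLS can be inconsistent (Mikusheva and Sølvsten, 2025).

In CJN's notation, the condition on $q$ reads $\chi_n=O(L/n)$. It holds exactly when $\mathbb Ex$ is linear in $W$, as Kolesár et al. (2026) assume. Under weak dependence, any $\chi_n\to0$ is covered by taking $L$, and under (S) also $h$, large enough.

The number $\nu$ bounds the share of the residual variation in $x$ that falls in one cluster. It is $O(1/G)$ if the $\hat v_i$ have bounded second moments, in which case we call the design *balanced*. For every design, $\nu=O(L^2/n)$, because $\|S\|=O(L)$.

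### 3.3 Motivating Examples

*Time series and spatial regression.* Condition (S) covers regressions with many seasonal dummies, distributed lags of exogenous variables, or splines in location.

*Grouped data with fixed effects.* Condition (C) covers clustered worker–firm and student–teacher data. The fixed effects may be nested in the clusters, cut across them, or both.

*Two-way clustering.* In an $R\times R$ array with row and column shocks, the dependency graph in (N) links cells that share a row or a column. Both $L$ and $G$ are then of order $R$.

## 4 Results

### 4.1 Asymptotic Normality

We begin with the infeasible statistic.

**Theorem 1.** *Suppose Assumptions 1–3 hold. Suppose also that $n/\Sigma=O_p(1)$ under (S), that $\lambda\|\mathcal B(\hat v\hat v')\|_F=o_p(\Sigma)$ under (C), or that $nLG^{-1/3}=o_p(\Sigma)$ under (N). Then*
$$\|\hat v\|^2(\hat\beta-\beta)/\Sigma^{1/2}\to_d\mathcal N(0,1).$$

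### 4.2 Variance Estimation

Under serial or spatial dependence, the covariates cost nothing in the rate.

**Theorem 2.** *Suppose Assumptions 1(S), 2 and 3 hold. Then*
$$(\hat\Sigma-\Sigma)/n=O_p\big(h^{-s}+\sqrt{h^p/n}\big).$$
*If $n/\Sigma=O_p(1)$, then (2) holds.*

These are the bias and standard deviation terms familiar from kernel estimation with fixed $K$.

**Theorem 3.** *Suppose Assumptions 1(C), 2 and 3 hold.*

*(a) $\hat\Sigma-\Sigma=O_p\big(n\sqrt{\lambda L}\,\nu^{1/3}\big)$.*

*(b) If $\mu=o(G^{1/6})$, then $\mathbb P[\hat\epsilon=0]\to1$ and $\hat\Sigma-\Sigma=O_p(n\lambda\mu G^{-1/2})$.*

*If an applicable rate in (a) or (b) is $o_p(\Sigma)$, then (2) holds. In balanced designs, whatever the dependence within clusters,*
$$\frac{\hat\Sigma-\Sigma}{nL}=O_p\big(\min\{LG^{-1/2},G^{-1/3}\}\big). \tag{5}$$

The normalization $nL$ is the order of $\Sigma$ when $x$ and $u$ share cluster-level dependence. Theorem 3 gives (2) under the following conditions on cluster size.

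| Dependence within clusters | Order of $\Sigma$ at least | Any design | Balanced design |
|---|---|---|---|
| $\lambda,\mu$ bounded | $n$ | $L=o(n)$ | $L=o(n)$ |
| unrestricted | $nL$ | $L=o(n^{1/2})$ | $L=o(n)$ |
| unrestricted | $n$ | $L=o(n^{1/5})$ | $L=o(n^{1/4})$ |

Negligible cluster sizes are needed even without covariates (Kojevnikov and Song, 2023), so the entries $L=o(n)$ cannot be improved.

**Remark 1.** The condition on $q$ can be exchanged for a leverage condition on whole clusters. Suppose the diagonal blocks of $P$ satisfy $\|P_{gg}\|\le1/2-c$ for some $c>0$. For block diagonal $\Lambda$,
$$\|M\Lambda M\|_F^2\ge\|\Lambda\|_F^2-\|P\Lambda\|_F^2-\|\Lambda P\|_F^2\ge2c\|\Lambda\|_F^2.$$
Thus $\|A_0\|_F^2\le\|\mathcal B(\hat v\hat v')\|_F^2/(2c)$, and $\hat\epsilon=0$ once $\hat\eta\le2c$. By Lemma 2, (2) then holds under the condition for (C) in Theorem 1, even if $x$ is nonrandom.

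The same estimator handles overlapping clusters.

**Theorem 4.** *Suppose Assumptions 1(N), 2 and 3 hold. Suppose also that $\Omega$ does not depend on $x$, or that $L=o(n^{1/7})$. Then $\hat\Sigma-\Sigma=O_p(nLG^{-1/3})$. If this rate is $o_p(\Sigma)$, then (2) holds.*

The covariance $\Omega$ may still depend on $W$ in any way.

### 4.3 Limits to Variance Estimation

We now show that (5) is optimal and that some bias is necessary. An estimator is any measurable function of $(y,x,W)$.

**Theorem 5.** *Fix $\kappa\in(0,1)$. Consider $G\to\infty$ clusters of equal size $L\ge16/\kappa$.*

*(a) There are designs $W$ with $\max_iP_{ii}\le\kappa$, and families $\mathcal P_n$ of Gaussian distributions, with the following properties. Uniformly over $\mathcal P_n$, Assumptions 1(C), 2 and 3 hold with $q=r=0$, the design is balanced, and $\Sigma$ is of exact order $nL$ in probability. For some $c>0$ depending only on $\kappa$, every estimator $\tilde\Sigma$ satisfies*
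$$\liminf_{n\to\infty}\ \sup_{\mathbb P\in\mathcal P_n}\mathbb P\Big[\frac{|\tilde\Sigma-\Sigma|}{nL}\ge c\min\{LG^{-1/2},G^{-1/3}\}\Big]\ge\frac13 .$$

*(b) If $L\ge8\sqrt G/\kappa$, there are designs and distributions with the same regularity properties under which $\hat\Sigma/\Sigma\to_p1$, but no estimator of the following kind is ratio-consistent: $u'Au$, where $A=MAM$ is a symmetric function of $x$ and $\langle A,\Omega\rangle=\hat v'\Omega\hat v$ for all block diagonal $\Omega$.*

Part (b) includes every conditionally unbiased quadratic form in the OLS residuals. Together, (5) and part (a) show that $\Sigma/n$ can be estimated with vanishing error, uniformly over balanced designs, if and only if $L=o(n^{1/4})$.

Finally, two of our side conditions cannot be dropped.

**Theorem 6.** *Fix $\kappa\in(0,1)$ and $\chi>0$. In each of the following cases there are designs with $\max_iP_{ii}\le\kappa$, and a family of distributions, over which no estimator satisfies $\tilde\Sigma/\Sigma\to_p1$ uniformly.*

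*(a) Assumptions 1(C) and 2 hold with $L$ fixed, $r=0$ and $\Sigma$ of order $n$, but $\|q\|^2=\chi n$.*

*(b) Assumptions 1(N), 2 and 3 hold for two-way clustering, with $q=r=0$ and $\Sigma$ of order $nL$, but $\Omega$ may depend on $x$.*

For $\kappa<1/2$, the example in (a) meets all the conditions of CJN's Theorem 4 except that errors are correlated within clusters. Their theorem therefore does not extend as stated.

## 5 Conclusion

One regularized variance estimator gives asymptotically exact OLS inference with many covariates under serial, spatial, cluster and multiway dependence. Under weak dependence the covariates do not slow convergence. Under strong cluster dependence they impose a cube-root rate, which the estimator attains.

Some questions remain. Our lower bound has $\Sigma$ of order $nL$, so we do not know the sharp cluster size for ratio consistency when $\Sigma$ is much smaller. We also do not know whether (5) can be attained in unbalanced designs. The results are asymptotic, and we have not studied the estimator by simulation.

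## Appendix: Proofs

### A.1 Preliminary Lemmas

Note that $\|\hat v\|^2=O_p(n)$ and $\operatorname{tr}\Omega\le Cn$. Under (S), summing over dyadic shells gives
$$\sum_{j:\,\mathsf d_{ij}>\rho}(1+\mathsf d_{ij})^{-a}\le C\rho^{p-a},\qquad a>p,\ \rho\ge1. \tag{6}$$

**Lemma 1.** *Let $Z$ be centered, with $\mathbb EZ_i^4\le C$ and covariance matrix $\Gamma$.*

*(a) If $\sim$ is a dependency graph for $Z$, then $\|\Gamma\|\le CL$ and $\mathbb V[Z'AZ]\le CL^2\|A\|_F^2$.*

*(b) If $Z$ is as in (S), then $\|a'Z\|_{L^4}\le C\|a\|$, $\mathbb V[Z'AZ]\le C\|A\|_F^2$, and $|\Gamma_{ik}|\le C(1+\mathsf d_{ik})^{-p-s}$.*

*Proof.* We may take $A$ symmetric.

(a) Each row of $\Gamma$ has at most $L$ nonzero entries, all bounded. Also
$$\mathbb V[Z'AZ]=2\operatorname{tr}(A\Gamma A\Gamma)+\sum A_{ij}A_{kl}\operatorname{cum}(Z_i,Z_j,Z_k,Z_l).$$
The cumulants are bounded, and vanish unless $\{i,j,k,l\}$ is connected. Given $(i,j)$, this leaves at most $12L^2$ pairs $(k,l)$. Now use $2|A_{ij}A_{kl}|\le A_{ij}^2+A_{kl}^2$.

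(b) The matrix $\Delta=(\delta_{ij})$ has bounded row and column sums, so $\|\Delta\|\le C$. Reveal the shocks one at a time and write $Z_i=\sum_jD_{ij}$ as a sum of martingale differences. Then $\|D_{ij}\|_{L^4}\le\delta_{ij}$, and Burkholder's inequality gives
$$\|a'Z\|_{L^4}^2\le C\sum_j\Big(\sum_i|a_i|\delta_{ij}\Big)^2\le C\|a\|^2.$$
By the Efron–Stein inequality,
$$\mathbb V[Z'AZ]\le\tfrac12\sum_j\mathbb E\big[(Z-Z^{(j)})'A(Z+Z^{(j)})\big]^2\le2\sum_j\Big(\sum_i\delta_{ij}\|(AZ)_i\|_{L^4}\Big)^2\le C\|A\|_F^2.$$
Finally, $|\Gamma_{ik}|\le\sum_j\delta_{ij}\delta_{kj}$, and for each $j$ one of $\mathsf d_{ij},\mathsf d_{kj}$ is at least $\mathsf d_{ik}/2$. ∎

Define the conditional bias $\mathsf b(\epsilon)=\langle\hat v\hat v'-A_\epsilon,\Omega\rangle$.

**Lemma 2.** *$\hat\Sigma-\Sigma=O_p(\lambda\|A_{\hat\epsilon}\|_F)-\mathsf b(\hat\epsilon)$. If $\Omega=\mathcal B\Omega$, then $\mathsf b(0)=0$.*

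*Proof.* Write $\hat u=MU+e$. Then $\|e\|\le2\|Mr\|+|\hat v'U|/\|\hat v\|=O_p(\sqrt\lambda)$, because $\Sigma\le\lambda\|\hat v\|^2$. The matrix $A=A_{\hat\epsilon}$ is symmetric, is a function of $x$, and equals $MAM$. Hence
$$\hat\Sigma=U'AU+2e'AU+e'Ae.$$
By (4), $U'AU=\langle A,\Omega\rangle+O_p(\lambda\|A\|_F)$ and $\|AU\|=O_p(\sqrt\lambda\|A\|_F)$. This proves the first claim. The second holds because $T_0\mathcal B=\mathcal{MB}$ and $\mathcal M(\hat v\hat v')=\hat v\hat v'$. ∎

**Lemma 3.** *$\|A_0\|_F=O_p(\mu\sqrt{nL})$. If $\mu=o(G^{1/6})$, then $\mathbb P[\hat\epsilon=0]\to1$.*

*Proof.* Let $E_1,\dots,E_D$, with $D\le nL$, be an orthonormal basis of the range of $T_0$. By (4),
$$\mathbb E\|T_0(VV')\|_F^2=\|T_0S\|_F^2+\sum_k\mathbb V[V'E_kV]\le\mu^2(n+nL).$$
Also $A_0=T_0((V+q)(V+q)')$, so $\|A_0-T_0(VV')\|_F\le2\|q\|\|V\|+\|q\|^2=O_p(\sqrt{nL})$. Therefore $\|A_0\|_F/\|\hat v\|^2=O_p(\mu G^{-1/2})$, while $\hat\eta\ge G^{-1/3}$. ∎

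**Lemma 4.** *For $t>0$, let $F_t=t\Phi(\Phi+t)^{-2}$. Then*
$$\|\mathcal BF_t\mathcal B\|\le t,\qquad \|F_t\mathcal B\|=\|\mathcal BF_t\|\le\sqrt t,\qquad \|\mathcal BF_t(A)\|_F\le\|\mathcal{BM}(A)\|_F. \tag{7}$$
*Suppose that $\Omega=\mathcal B\Omega$, that $\hat\eta=O_p(\bar\nu^{1/3})$ for some $\bar\nu>0$, and that for all $t\in(0,1]$,*
$$\mathbb E\big|(V+q)'F_t(\Omega)(V+q)\big|\le Cn\sqrt{\lambda L}\,\big\{t+(t\bar\nu)^{1/4}\big\}. \tag{8}$$
*Then $\hat\Sigma-\Sigma=O_p(n\sqrt{\lambda L}\,\bar\nu^{1/3})$.*

*Proof.* Write $F_t=f(\Phi)$, where $0\le f(\phi)\le\min(1,t/\phi)$ and $f(0)=0$. We have $F_t=\mathcal MF_t\mathcal M$ and $\Phi=(\mathcal{MB})(\mathcal{MB})^*$. Hence $\|\mathcal BF_t\mathcal B\|\le\sup_\phi\phi f(\phi)$ and $\|\mathcal BF_t(A)\|_F^2=\langle A,\Phi f(\Phi)^2A\rangle$. These imply (7).

Next, $T_0-T_\epsilon=\int_0^\epsilon F_t\,dt/t$ and $\mathsf b(0)=0$, so
$$\mathsf b(\epsilon)=\int_0^\epsilon(V+q)'F_t(\Omega)(V+q)\,\frac{dt}t .$$
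By (8), for nonrandom $\bar\epsilon\le1$,
$$\mathbb E\sup_{\epsilon\le\bar\epsilon}|\mathsf b(\epsilon)|\le Cn\sqrt{\lambda L}\,\{\bar\epsilon+(\bar\epsilon\bar\nu)^{1/4}\}.$$
Take $\bar\epsilon=\min(1,C'\bar\nu^{1/3})$ with $C'$ large. By (3), $\mathsf b(\hat\epsilon)=O_p(n\sqrt{\lambda L}\,\bar\nu^{1/3})$. Finally, $\lambda\|A_{\hat\epsilon}\|_F\le\lambda\hat\eta\|\hat v\|^2$ and $\lambda=O(L)$, so Lemma 2 completes the proof. ∎

### A.2 Proof of Theorem 1

We have $\|\hat v\|^2(\hat\beta-\beta)=\hat v'U+\hat v'r$, and $|\hat v'r|\le\|\hat v\|\|Mr\|=o_p(\Sigma^{1/2})$. It remains to treat $\hat v'U/\Sigma^{1/2}$, which we do conditionally on $x$.

We use the following bound (Ross, 2011, Section 3.2). Let centered variables $\xi_i$ have a dependency graph with neighborhoods of size at most $D$, and let $\sigma^2=\mathbb V[\sum\xi_i]$. Then the Wasserstein distance from $\sum\xi_i/\sigma$ to $\mathcal N(0,1)$ is at most
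$$C\Big\{D^2\sigma^{-3}\sum\mathbb E|\xi_i|^3+D^{3/2}\sigma^{-2}\Big(\sum\mathbb E\xi_i^4\Big)^{1/2}\Big\}.$$

*Case (N).* The bound is $O_p(L^2n\Sigma^{-3/2}+L^{3/2}n^{1/2}\Sigma^{-1})=o_p(1)$.

*Case (C).* By (4), $\sum_g\mathbb E[(\hat v_g'U_g)^4|x]\le2\lambda^2\|\mathcal B(\hat v\hat v')\|_F^2=o_p(\Sigma^2)$. This is Lyapunov's condition.

*Case (S).* We truncate as in El Machkouri, Volný and Wu (2013). Let $a=\hat v/\|\hat v\|$. Lemma 1(b) gives $\mathbb E\sum_i(MV)_i^4\le Cn$, and $\|q\|^2=o(n)$, so $\max_i|a_i|\to_p0$. Also, $\sigma^2=a'\Omega a$ is bounded away from zero in probability.

Let $U_i^\rho$ be the conditional mean of $U_i$ given $x$ and the shocks within distance $\rho$ of $i$. By the Efron–Stein inequality and (6), $\|U_i-U_i^\rho\|_{L^2}\le\zeta_\rho:=C\rho^{-p/2-s}$. The $L^2$ dependence coefficients of $U-U^\rho$ are therefore at most $2\min(\delta_{ij},\zeta_\rho)$. Their row and column sums are at most $C(\rho_1^p\zeta_\rho+\rho_1^{-s})$ for every $\rho_1\ge1$. By Efron–Stein again, $\mathbb V[a'(U-U^\rho)|x]\to0$ as $\rho\to\infty$, uniformly in $n$ and $x$.

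For fixed $\rho$, the variables $a_iU_i^\rho$ have a dependency graph of bounded degree. The Wasserstein bound is then at most a constant times $\max_i|a_i|$, on the event that the variance of $a'U^\rho$ exceeds a given positive number. Let $n\to\infty$ and then $\rho\to\infty$. ∎

### A.3 Proof of Theorem 2

Here $\lambda$ and $\mu$ are bounded. By Lemma 3, $\hat\epsilon=0$ with probability approaching one, and $\|A_0\|_F=O_p(\sqrt{nh^p})$.

Let $\Omega^\circ=\Omega-\mathcal B\Omega$. Lemma 1(b) and (6) give $\|\Omega^\circ\|\le Ch^{-s}$ and $\|\Omega^\circ\|_F^2\le Cnh^{-p-2s}$. As in Lemma 2, $\mathcal B\Omega$ contributes no bias. Hence
$$|\mathsf b(0)|\le\|\hat v\|^2\|\Omega^\circ\|+\|A_0\|_F\|\Omega^\circ\|_F=O_p(nh^{-s}).$$
Apply Lemma 2 and Theorem 1. ∎

### A.4 Proof of Theorem 3

Pad cluster subvectors and blocks with zeros, so that $V=\sum_aV_a$ and $\Omega=\sum_a\Omega_a$. By (C), $\Omega_a$ is a function of $V_a$ alone. We have
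$$\mathbb E\|V_a\|^2\le CL,\qquad\sum_a\mathbb E\|V_a\|^4\le CnL,\qquad\|S\|\le CL.$$
Also $\|\Omega\|_F^2\le\lambda\operatorname{tr}\Omega\le\omega^2:=Cn\lambda$ almost surely.

Part (b) follows from Lemmas 2 and 3. For part (a), we verify the conditions of Lemma 4 with $\bar\nu=\nu$.

*Step 1: the size of $\hat\eta$.* For symmetric $B$, independence across clusters gives
$$\mathbb V[V'BV]\le2\operatorname{tr}(BSBS)+\sum_a\mathbb E(V_a'BV_a)^2. \tag{9}$$
Define $B_g\succeq0$ by $V'B_gV=\|(MV)_g\|^2$, so that $\sum_gB_g=M$. Let $\tau_g=\operatorname{tr}(B_gS)$, which is at most $n\nu$. Since $\operatorname{tr}(B_gSB_gS)\le\tau_g^2$,
$$\sum_g\mathbb E\|(MV)_g\|^4\le3\sum_g\tau_g^2+\sum_a\mathbb E\|V_a\|^4\le Cn^2\nu.$$
As $\|q\|^4=O(nL)$, we obtain $\|\mathcal B(\hat v\hat v')\|_F^2=\sum_g\|\hat v_g\|^4=O_p(n^2\nu)$. Thus $\hat\eta=O_p(\nu^{1/3})$.

*Step 2: an auxiliary bound.* Fix $t\le1$ and write $F=F_t$. For a set $I$ of clusters, let $V_I=\sum_{a\in I}V_a$ and $\Omega_I=\sum_{a\in I}\Omega_a$. We claim that
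$$\mathbb E\|F(\Omega_I)V_I\|^2\le C\omega^2n\min(t,\nu). \tag{10}$$
Put $Y_a=F(\Omega_a)V_a$, and use the standard decoupling device. If $I'$ contains each element of $I$ independently with probability $1/2$, then
$$F(\Omega_I)V_I=\sum_{a\in I}Y_a+4\,\mathbb E_{I'}\big[F(\Omega_{I'})V_{I\setminus I'}\big].$$
By independence and (7), the last term has second moment at most $16\|S\|\,t\omega^2\le CLt\omega^2$. The $Y_a$ are independent, and
$$\sum_a\mathbb E\|Y_a\|^2\le t\sum_a\mathbb E\big[\|\Omega_a\|_F^2\|V_a\|^2\big]\le CLt\omega^2.$$
Since $Lt\le n\min(t,\nu)$, it remains to bound the mean of $\sum_{a\in I}Y_a$. For a nonrandom unit vector $z$,
$$z'\sum_{a\in I}\mathbb EY_a=\sum_{a\in I}\mathbb E\langle\Omega_a,\mathcal BF(zV_a')\rangle\le\omega\Big(\sum_a\mathbb E\|\mathcal BF(zV_a')\|_F^2\Big)^{1/2}.$$
By (7), the sum in parentheses is at most $t\,\mathbb E\|V\|^2\le Ctn$. It is also at most
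$$\sum_a\sum_g\|(Mz)_g\|^2\,\mathbb E\|(MV_a)_g\|^2=\sum_g\|(Mz)_g\|^2\tau_g\le n\nu.$$
This proves (10).

*Step 3: verification of (8).* Expand
$$(V+q)'F(\Omega)(V+q)=\Big\langle\sum_aV_aV_a',F(\Omega)\Big\rangle+\sum_{a\ne c}V_a'F(\Omega)V_c+2q'F(\Omega)V+q'F(\Omega)q.$$
In the first term, both $\sum_aV_aV_a'$ and $\Omega$ are block diagonal. By (7), its mean absolute value is at most $Ct\omega\sqrt{nL}$.

For the second term, let $I$ contain each cluster independently with probability $1/2$. The term equals
$$4\,\mathbb E_I\big[V_{I^c}'F(\Omega_I)V_I+V_I'F(\Omega_{I^c})V_{I^c}\big].$$
In each product, the left factor is centered and independent of the rest. By (10) and $\|S\|\le CL$, the mean absolute value is at most $C\omega\sqrt{nL\min(t,\nu)}$.

The third term obeys the same bound, by (10) and $\|q\|^2\le CL$. So does the fourth, which is at most $CL\sqrt t\,\omega$ in absolute value. Since $\min(t,\nu)\le\sqrt{t\nu}$, (8) follows. This proves (a).

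*Step 4: conclusion.* Step 1 gives $\|\mathcal B(\hat v\hat v')\|_F=O_p(n\sqrt\nu)$, and $\nu=O(1)$. Also $\Phi\preceq T_0$ gives $\|\mathcal B(\hat v\hat v')\|_F\le\|A_0\|_F$. So if the rate in (a) or (b) is $o_p(\Sigma)$, Theorem 1 applies and (2) follows.

For (5), take $\lambda=\mu=CL$. Use (b) along subsequences with $L/G^{1/6}\to0$, and (a) along subsequences where this ratio is bounded away from zero. ∎

### A.5 Proof of Theorem 4

Take $\lambda=\mu=CL$. If $L=o(n^{1/7})$, then $L=o(G^{1/6})$, and the rate follows from Lemmas 2 and 3.

Now let $\Omega$ be nonrandom. Since $\|\mathcal B(\hat v\hat v')\|_F^2\le L\sum_i\hat v_i^4$, we have $\hat\eta=O_p(G^{-1/3})$. Both $S$ and $\Omega$ are fixed by $\mathcal B$ and have Frobenius norm $O(\sqrt{nL})$. By (7),
$$|\langle S,F_t(\Omega)\rangle|\le CtnL,\qquad\|F_t(\Omega)\|_F\le C\sqrt{tnL}.$$
The first quantity is the absolute mean of $V'F_t(\Omega)V$. By (4), the standard deviation of that form is at most $CL\|F_t(\Omega)\|_F\le CnL\sqrt{t/G}$. The root mean squares of the terms involving $q$ obey the same bound. Thus (8) holds with $\bar\nu=1/G$. Apply Lemma 4 and Theorem 1. ∎

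### A.6 Proof of Theorem 5

*Nuisance coefficients.* In this proof and the next, $\beta=0$ and $\gamma$ is unrestricted. Give $W\gamma$ the prior $\mathcal N(0,aP)$. For fixed $n$ and $U$, the total variation distance between $\mathcal N(PU,aP)$ and $\mathcal N(0,aP)$ vanishes as $a\to\infty$. Up to an arbitrarily small error, $Py$ is therefore independent noise with the same law under every hypothesis, and may be ignored. The same applies to $Px$ when $\mathbb Ex$ ranges over the column space of $W$, as it does in this proof.

*The design.* Put
$$k=\lfloor\min(\kappa L/8,G^{1/6})\rfloor,\qquad\ell=k^2,\qquad J=\lfloor G/\ell\rfloor,\qquad m=\lfloor L/(4k)\rfloor,\qquad N=2km.$$
For large $G$ we have $k\ge2$, $m\ge1/\kappa$ and $L/4\le N\le L/2$.

Form $J$ blocks of $\ell$ clusters. Each block has its own set of $\ell$ *labels*. Index both its clusters and its labels by pairs $(a,b)\in\{1,\dots,k\}^2$. In cluster $(a,b)$, select the following disjoint cells:

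- a main cell of $N$ observations, with label $(a,b)$;
- a first group of $k$ cells of $m$ observations, with labels $(a,1),\dots,(a,k)$;
- a second group of $k$ cells of $m$ observations, with labels $(b,1),\dots,(b,k)$.

Each label is carried by exactly $2N$ observations. Let $H$ be the span of the normalized label indicators, which form an orthonormal basis, and let $P_H$ project on $H$. Let $W$ span the orthogonal complement of $H$ within the span of the cell indicators. Then $P_{ii}\le1/m\le\kappa$, and $M$ agrees with $P_H$ on the span of the cell indicators.

*The distributions.* Let $\theta\in[0,1]$ and $\alpha=1-\sqrt{1-\theta}$. For each block choose signs $z\in\{\pm1\}^\ell$, indexed by labels. Each cluster $(a,b)$ draws independent standard normals $\xi_1,\xi_2$, and assigns to its cells the values

- $\xi_1$ on the main cell;
- $2z_{ac}(\sqrt{\theta/2}\,\xi_2-\alpha z_{ab}\xi_1)$ on the first-group cell with label $(a,c)$;
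- $2z_{bc}\sqrt{\theta/2}\,\xi_2$ on the second-group cell with label $(b,c)$.

Add independent standard normal noise to all $n$ observations. Generate $V$ and $U$ independently in this way, with signs $z^V$ and $z^U$. For given signs, the clusters are independent and Gaussian with bounded variances.

Let $z_a$ be the vector $z$ with all entries outside $\{(a,c):c\le k\}$ set to zero, and let $e_{ab}$ be a coordinate vector. Apart from the noise, cluster $(a,b)$ contributes to the $H$-coordinates of its block the vector
$$\sqrt{N/2}\,\Big\{\xi_1\big(I-\alpha z_az_a'/k\big)e_{ab}+\xi_2\sqrt{\theta/2}\,(z_a+z_b)/k\Big\}.$$
Sum the covariances of the expression in braces over $(a,b)$. The $\xi_1$ terms give $I-(\theta/k)\sum_az_az_a'$. The $\xi_2$ terms give $(\theta/k)\sum_az_az_a'+\theta zz'/\ell$. Hence the $H$-coordinates of $MV$ in each block have law
$$\mathcal N\big(0,\sigma^2(I+\vartheta zz'/\ell)\big),\qquad\sigma^2=1+N/2,\qquad\vartheta=\theta N/(N+2),$$
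with $z=z^V$. The blocks are independent, and the remaining coordinates of $MV$ are independent standard normals. The same holds for $MU$ with $z=z^U$.

Since $(P_H)_{ii}\le1/(2N)$, the $\hat v_i$ have bounded variances. Both $\|\hat v\|^2$ and $\|P_H\hat v\|^2$ are of exact order $n$ in probability. Also $\sigma^2\|P_H\hat v\|^2\le\Sigma\le CL\|\hat v\|^2$. This verifies the stated regularity properties.

*Two priors.* Choose $\vartheta^4=\ell^2/(50J)$. Since $\ell^3\le G$ and $J\ge G/(2\ell)$, we have $\vartheta<1/2$ and $\theta<1$. Draw the signs uniformly and independently across blocks. Under prior 0, $z^V$ and $z^U$ are independent. Under prior 1, they are equal.

We compare the two mixtures by the second moment method (Ingster and Suslina, 2003). Let $f_z$ be the density of $\mathcal N(0,I+\vartheta zz'/\ell)$ relative to $\mathbb Q=\mathcal N(0,I_\ell)$. Then $f_z\ge(1+\vartheta)^{-1/2}$, and a Gaussian integral gives
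$$\psi(z,\tilde z):=\mathbb E_{\mathbb Q}[f_zf_{\tilde z}]=\big(1-\vartheta^2(z'\tilde z/\ell)^2\big)^{-1/2}.$$
After division by $\sigma$, the data of one block have density $p_0=\mathbb E_zf_z\otimes\mathbb E_zf_z$ or $p_1=\mathbb E_z[f_z\otimes f_z]$ relative to $\mathbb Q\otimes\mathbb Q$. By symmetry, $\mathbb E_{\tilde z}\psi(z,\tilde z)$ does not depend on $z$. Hence $\int(p_1-p_0)^2=\mathbb V[\psi]$, for independent uniform $z,\tilde z$.

Now $0\le\psi-1\le\vartheta^2(z'\tilde z/\ell)^2$ and $\mathbb E(z'\tilde z)^4\le3\ell^2$. Therefore
$$\int\frac{(p_1-p_0)^2}{p_0}\le(1+\vartheta)\mathbb V[\psi]\le\frac{9\vartheta^4}{2\ell^2}.$$
For all $J$ blocks together, the chi-square divergence is at most $e^{0.09}-1$. The total variation distance between the two laws of $(Mx,My)$ is thus below $1/6$.

*Separation.* Let $w_j$ be the $H$-coordinates of $\hat v/\sigma$ in block $j$. Then
$$\Sigma=\sigma^2\|P_H\hat v\|^2+\|(I-P_H)\hat v\|^2+\sigma^4\vartheta\,\Xi,\qquad\Xi=\sum_{j\le J}(w_j'z_j^U)^2/\ell.$$
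The first two terms are observed. The sum $\Xi$ has mean $J(1+\vartheta/\ell)$ under prior 0 and $J(1+\vartheta)$ under prior 1, with variance $O(J)$ under both. The means differ by at least $3J\vartheta/4$. Since $J\vartheta^2=\ell\sqrt{J/50}\to\infty$, $\Xi$ lies within $J\vartheta/8$ of its mean with probability approaching one.

On that event, any estimate with $|\tilde\Sigma-\Sigma|<\sigma^4\vartheta^2J/4$ identifies the prior correctly by choosing the nearer mean. But every test errs with probability at least $5/12-o(1)$ under one of the priors. Finally, $\sigma^4\vartheta^2J$ is of exact order $L^2k\sqrt G=nL\,kG^{-1/2}$. This proves (a).

*Part (b).* Use the same construction with $k=\lfloor\sqrt G\rfloor$ and $\theta=0$, so that $J=1$ for large $G$. The regularity properties still hold, and (5) gives $\hat\Sigma/\Sigma\to_p1$.

Any two labels now occur together in some cluster, and $M$ maps each cell indicator to a multiple of its label indicator. So the matrices $M\Omega M$, with $\Omega$ block diagonal, span all symmetric matrices on $H$. Unbiasedness therefore forces $P_HAP_H=P_H\hat v\hat v'P_H$. Since $M\Omega M\succeq\sigma^2P_H$,
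$$\mathbb V[u'Au|x]=2\operatorname{tr}(A\Omega A\Omega)\ge2\sigma^4\|P_H\hat v\|^4,$$
and the right side is of order $\Sigma^2$. A centered Gaussian quadratic form has kurtosis at most $15$. By the Paley–Zygmund inequality, $|u'Au/\Sigma-1|$ exceeds a positive constant with probability bounded away from zero. ∎

### A.7 Proof of Theorem 6

In each case we give two models, indexed by $\pi\in\{0,1\}$. They have the same law for $x$, and the ratio of their values of $\Sigma$ converges to a constant other than one. The Kullback–Leibler divergence between their laws for $(x,My)$ is bounded, so the total variation distance is bounded away from one. After removing $\gamma$ as in Section A.6, no consistent test can separate the models. Hence no estimator is ratio-consistent under both.

(a) Fix $L\ge1/\kappa$. Let $\Pi$ project on the cluster indicators, let $W$ span their differences, and let $\iota$ be the vector of ones. Then $P_{ii}\le1/L$. Take
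$$x=\sqrt\chi\,\iota+V,\qquad V\sim\mathcal N(0,I),\qquad U\sim\mathcal N(0,I+\pi\Pi),$$
with $U$ and $V$ independent. Then $M\Omega M=M+\pi\iota\iota'/n$, so the two laws of $My$ differ only in the variance of one coordinate, which is $1$ or $2$. However,
$$\Sigma/n\to_p1-1/L+(1+\pi)\chi.$$

(b) Take an $R\times R$ array of cells, each with a fixed number $m\ge1/\kappa$ of observations. Link observations that share a row or a column. Let $H$ be the span of the row and column indicators, and let $W$ span its orthogonal complement within the span of the cell indicators. Then $P_{ii}\le1/m$. In cell $(a,b)$ set
$$x=\xi_b,\qquad U=\alpha_a+\zeta_b+\pi\tilde\alpha_a\xi_b.$$
Here the $\xi_b$ are independent uniform signs with average $\bar\xi$, and $\alpha_a,\tilde\alpha_a,\zeta_b$ are independent standard normals, independent of $x$. Then $\hat v=x$ and
$$\Sigma=m^2R^3(1+\pi+\bar\xi^2).$$

Given $x$, the vector $My$ is Gaussian on $H$. When $\pi=0$, its covariance is at least $mR\,P_H$. Setting $\pi=1$ adds $\sum_aw_aw_a'$, where $w_a$ is the projection on $H$ of the vector that equals $x$ in row $a$ and zero elsewhere. Direct calculation gives
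$$w_a'w_c=m\{1-\bar\xi^2+R\bar\xi^2\,\mathbf 1(a=c)\}.$$
The added covariance thus has Frobenius norm at most $mR(1+\sqrt R\,\bar\xi^2)$. The conditional divergence of model 1 from model 0 is then at most $(1+\sqrt R\,\bar\xi^2)^2/4$, which has bounded expectation. ∎

## References

Anatolyev, S., and C. F. Ng (2026): "Many Covariate and Cluster Robust Estimation and Inference."

Cameron, A. C., J. B. Gelbach, and D. L. Miller (2011): "Robust Inference with Multiway Clustering," *Journal of Business & Economic Statistics*, 29.

Cattaneo, M. D., A. Gong, M. Jansson, and W. K. Newey (2022): "Cluster Robust Inference in Linear Regression Models with Many Covariates," working paper.

Cattaneo, M. D., M. Jansson, and W. K. Newey (2018): "Inference in Linear Regression Models with Many Covariates and Heteroscedasticity," *Journal of the American Statistical Association*, 113.

Chen, Y. (2026a): "Robust Variance Estimation in Linear Regression: A Projection-Geometry Perspective," arXiv:2609.01804.

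Chen, Y. (2026b): "Covariance Identification from Regression Residuals," arXiv:2610.41722.

Conley, T. G. (1999): "GMM Estimation with Cross Sectional Dependence," *Journal of Econometrics*, 92.

D'Adamo, R. (2019): "Cluster-Robust Standard Errors for Linear Regression Models with Many Controls," arXiv:1806.07314.

El Machkouri, M., D. Volný, and W. B. Wu (2013): "A Central Limit Theorem for Stationary Random Fields," *Stochastic Processes and their Applications*, 123.

Hansen, B. E. (2025): "Jackknife Standard Errors for Clustered Regression," working paper.

Hartley, H. O., J. N. K. Rao, and G. Kiefer (1969): "Variance Estimation with One Unit per Stratum," *Journal of the American Statistical Association*, 64.

Ingster, Y. I., and I. A. Suslina (2003): *Nonparametric Goodness-of-Fit Testing under Gaussian Models*, Springer.

Jochmans, K. (2022): "Heteroscedasticity-Robust Inference in Linear Regression Models with Many Covariates," *Journal of the American Statistical Association*, 117.

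Kline, P., R. Saggio, and M. Sølvsten (2020): "Leave-Out Estimation of Variance Components," *Econometrica*, 88.

Kojevnikov, D., and K. Song (2023): "Some Impossibility Results for Inference with Cluster Dependence with Large Clusters," *Journal of Econometrics*, 237.

Kolesár, M., P. Min, W. Wang, and Y. Zhang (2026): "Cluster-Robust Inference for Quadratic Forms," arXiv:2602.13537.

Liang, K.-Y., and S. L. Zeger (1986): "Longitudinal Data Analysis Using Generalized Linear Models," *Biometrika*, 73.

Mikusheva, A., and M. Sølvsten (2025): "Linear Regression with Weak Exogeneity," *Quantitative Economics*, 16.

Newey, W. K., and K. D. West (1987): "A Simple, Positive Semi-Definite, Heteroskedasticity and Autocorrelation Consistent Covariance Matrix," *Econometrica*, 55.

Rao, C. R. (1970): "Estimation of Heteroscedastic Variances in Linear Models," *Journal of the American Statistical Association*, 65.

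Ross, N. (2011): "Fundamentals of Stein's Method," *Probability Surveys*, 8.

Verdier, V. (2020): "Estimation and Inference for Linear Models with Two-Way Fixed Effects and Sparsely Matched Data," *Review of Economics and Statistics*, 102.

Wu, W. B. (2005): "Nonlinear System Theory: Another Look at Dependence," *Proceedings of the National Academy of Sciences*, 102.
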